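\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hess}{Hess}
\newcommand{\R}{\mathbb R}
\newcommand{\Lie}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}

\title{\bf Lipschitz stability for anisotropic conductivities with finitely many unknowns}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract:} We study the anisotropic Calder\'on problem in dimension $n\ge3$ with data on a portion of the boundary. On every finite dimensional analytic family of smooth conductivities, finitely many measurements determine the conductivity with Lipschitz stability, up to a change of variables. No nondegeneracy of the family is assumed. For layered media with constant anisotropic conductivities and unknown curved interfaces in a finite dimensional family, we obtain Lipschitz stability with no change of variables. Both results rest on the solution of the linearized problem at an arbitrary piecewise smooth conductivity.

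\section{Introduction}

In a conductor $\Omega\subset\R^n$, $n\ge3$, the electric potential solves
\[
\dv(\sigma\nabla u)=0\quad\text{in }\Omega,
\]
where $\sigma$ is a symmetric, uniformly positive definite matrix field. Calder\'on's problem \cite{C} asks for $\sigma$, given the voltages and currents on a portion $\Sigma$ of $\partial\Omega$. As Tartar observed (see \cite{KV}), a change of variables which fixes $\Sigma$ does not affect these data.

One may therefore look for $\sigma$ up to changes of variables. Uniqueness in this sense was proved for real analytic coefficients in \cite{LeU,LaU}, and for smooth ones in the recent preprint \cite{O}. One may also look for structural assumptions which exclude changes of variables. Uniqueness holds for piecewise constant conductivities with known curved interfaces \cite{AdHG}, and for layered ones with unknown curved interfaces \cite{AdHGS}.

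Stability is in general at best logarithmic \cite{M}. Alessandrini and Vessella \cite{AV} showed that it becomes Lipschitz for isotropic conductivities which are constant on finitely many known cells. This has been extended to other finite dimensional isotropic models \cite{Ha,AS,ABFV} and to a known conformal class \cite{GS}. Alessandrini, Gaburro and Sincich \cite{AGS} asked for stability estimates in the fully anisotropic settings of \cite{AdHG,AdHGS}, and proved a H\"older estimate at the boundary. C\^arstea \cite{Ca} deduced interior H\"older stability on a known partition from uniqueness and analytic dependence on the parameters.

Here we prove that Tartar's example is the only obstruction to Lipschitz stability on finite dimensional analytic families of smooth conductivities (Theorem \ref{smooth}). This covers every finite dimensional linear space of smooth matrix fields. We also prove Lipschitz stability in the layered setting of \cite{AdHGS}, when the unknown interfaces depend on finitely many parameters (Theorem \ref{layers}).

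The first ingredient is the linearized problem. We show that, at any piecewise smooth $\sigma$, a matrix perturbation is invisible to first order only if it is an infinitesimal change of variables (Theorem \ref{linear}). This question was raised for smooth metrics in \cite{Sh}. For full data and conformally Euclidean metrics it is answered in \cite{MS}. For perturbations of a scalar potential see \cite{DKSU,BLU}.

Uniqueness does not imply injectivity of a derivative, so Theorem \ref{linear} does not follow from \cite{O}. However, we borrow the plan of \cite{O}: continue a kernel which solves one equation in each of its two variables, represent it by densities on small moving spheres, and compare the operators which raise and lower the degree of spherical harmonics. The use of common bases for the continuation goes back to \cite{Z}, and the comparison is a form of the Pestov identity of \cite{PSU}. We prove all these steps in the form needed here, where the perturbation is a matrix of measures. This generality lets us cross discontinuities of $\sigma$. Our estimate on spheres shows that a certain local operator has finite order, and the theory of conformal Killing tensors then identifies it as a vector field.

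The second ingredient deals with degeneracy. The usual passage from linearized uniqueness to Lipschitz stability \cite{Bo,AS} needs an injective derivative. In the anisotropic case this fails even for conductivities which are affine in $x$ (Remark \ref{example}). We compare instead the orders of vanishing of the data and of the unknown along curves in the parameter space, and make the comparison uniform by resolution of singularities. The model for this step is the valuative criterion of \cite{LT}. The use of analytic geometry in the parameter space follows \cite{Ca}.

Section \ref{results} contains the definitions and the statements. Sections \ref{kernel} and \ref{spheres} prove a local continuation result, and Section \ref{global} deduces Theorem \ref{linear} from it. The stability estimates are proved in Section \ref{stability}.

\section{Main Results}\label{results}

\subsection{Notation and assumptions}

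Throughout, $n\ge3$, $\Omega\subset\R^n$ is a bounded connected open set with $C^\infty$ boundary, and $\Sigma\subset\partial\Omega$ is open and nonempty. A \emph{conductivity} is a bounded, symmetric, uniformly positive definite matrix field $\sigma$. We put
\[
P=-\dv(\sigma\nabla\cdot),\qquad g=(\det\sigma)^{\frac1{n-2}}\sigma^{-1},
\]
so that $\sigma=\sqrt{\det g}\,g^{-1}$ and $P=-\sqrt{\det g}\,\Delta_g$.

\subsubsection{The local boundary maps}

For $f\in C_c^\infty(\Sigma)$ let $u_f$ solve $Pu_f=0$ with trace $f$. For $\psi\in C_c^\infty(\Sigma)$ with zero mean let $u^\psi$ solve $Pu^\psi=0$ with $\sigma\nabla u^\psi\cdot\nu=\psi$. The local Dirichlet-to-Neumann and Neumann-to-Dirichlet maps are
\[
\langle\Lambda_\sigma f,f'\rangle=\int_\Omega\sigma\nabla u_f\cdot\nabla u_{f'},\qquad
\langle\cN_\sigma\psi,\psi'\rangle=\int_\Omega\sigma\nabla u^\psi\cdot\nabla u^{\psi'}.
\]
They depend analytically on $\sigma\in L^\infty$. Their derivatives in the direction $h$ are
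\begin{equation}\label{derivative}
\int_\Omega h\nabla u_f\cdot\nabla u_{f'}\qquad\text{and}\qquad-\int_\Omega h\nabla u^\psi\cdot\nabla u^{\psi'}.
\end{equation}
Fix sequences $(f_i)$ and $(\psi_i)$ whose spans are dense among these voltages and currents, in $H^{1/2}$ and $H^{-1/2}$ respectively. We write
\[
|\Lambda|_M=\max_{i,j\le M}|\langle\Lambda f_i,f_j\rangle|,\qquad|\cN|_M=\max_{i,j\le M}|\langle\cN\psi_i,\psi_j\rangle|.
\]
These quantities are bounded by constant multiples of the operator norms.

\subsubsection{Changes of variables}

For a diffeomorphism $\Phi$ of $\overline\Omega$ and a vector field $X$ set
\begin{align*}
\Phi^*\sigma&=|\det D\Phi|\,(D\Phi)^{-1}(\sigma\circ\Phi)(D\Phi)^{-T},\\
\Lie_X\sigma&=(X\cdot\nabla)\sigma+(\dv X)\sigma-(DX)\sigma-\sigma(DX)^T.
\end{align*}
The second expression is the derivative of the first at the identity. If $\Phi|_\Sigma=\mathrm{id}$, then $\Lambda_{\Phi^*\sigma}=\Lambda_\sigma$. A direct computation shows that
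\[
J_X(u,v)=(\sigma\nabla u\cdot\nabla v)X-(X\cdot\nabla u)\sigma\nabla v-(X\cdot\nabla v)\sigma\nabla u
\]
satisfies
\begin{equation}\label{divJ}
\dv J_X(u,v)=(\Lie_X\sigma)\nabla u\cdot\nabla v+(X\cdot\nabla u)Pv+(X\cdot\nabla v)Pu.
\end{equation}
On a hypersurface with unit normal $\nu$ put $j_u=\sigma\nabla u\cdot\nu$ and
\[
\sigma_\nu=\sigma\nu\cdot\nu,\qquad\sigma_T=\sigma-\frac{\sigma\nu\otimes\sigma\nu}{\sigma_\nu},\qquad X_T=X-\frac{X\cdot\nu}{\sigma_\nu}\,\sigma\nu.
\]
Then $\sigma_T\nu=0$, $X_T\cdot\nu=0$, and
\begin{equation}\label{fluxJ}
J_X(u,v)\cdot\nu=(X\cdot\nu)\sigma_T\nabla u\cdot\nabla v-\frac{X\cdot\nu}{\sigma_\nu}j_uj_v-(X_T\cdot\nabla u)j_v-(X_T\cdot\nabla v)j_u.
\end{equation}

Let $S\subset\Omega$ be a compact smooth hypersurface without boundary, possibly empty or disconnected. A function is \emph{piecewise $C^k$} if it is $C^k$ off $S$, up to $\partial\Omega$ and up to $S$ from either side.

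\begin{definition}\label{gauge}
Let $\sigma$ be piecewise $C^\infty$. A piecewise $C^1$ vector field $X$ is a \emph{gauge field} for $h$ if $\Lie_X\sigma=h$ off $S$, and $(X\cdot\nu)\sigma_T$, $(X\cdot\nu)/\sigma_\nu$ and $X_T$ do not jump across $S$.
\end{definition}

By \eqref{fluxJ}, the conditions on $S$ say exactly that $J_X(u,v)\cdot\nu$ does not jump whenever $u,v$ satisfy the transmission conditions, that is, whenever $u,v,j_u,j_v$ do not jump.

\subsubsection{Finite dimensional families}

Let $\Theta\subset\R^d$ be open.

\begin{definition}
Conductivities $\sigma_p$, $p\in\Theta$, form an \emph{analytic family} if $\sigma_p(x)$ is $C^\infty$ on $\Theta\times\overline\Omega$ and $p\mapsto\sigma_p$ is real analytic with values in $L^\infty$.
\end{definition}

No analyticity in $x$ is required.

\begin{definition}\label{layered}
Let $\Omega_I\Subset\dots\Subset\Omega_1\Subset\Omega_0=\Omega$ be smooth domains, $I\ge1$, such that the layers $D_i=\Omega_{i-1}\setminus\overline{\Omega_i}$ and $D_{I+1}=\Omega_I$ are connected. Let $\Phi_p$, $p\in\Theta$, be diffeomorphisms of $\overline\Omega$, smooth in $(p,x)$ and equal to the identity near $\partial\Omega$. Assume that
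\begin{itemize}
\item[i)] no open piece of an interface $\Phi_p(\partial\Omega_i)$, $i\ge1$, lies in a hyperplane;
\item[ii)] different $p$ give different collections of interfaces, and for $e\in\R^d\setminus\{0\}$ the velocity $(\partial_e\Phi_p)\circ\Phi_p^{-1}$ is not everywhere tangent to them.
\end{itemize}
The \emph{layered family} consists of the conductivities $\sigma_{p,A}=\sum_iA_i\chi_{\Phi_p(D_i)}$, where $A=(A_1,\dots,A_{I+1})$ are constant positive definite symmetric matrices with $A_i\ne A_{i+1}$.
\end{definition}

Condition ii) only says that the parametrization is not redundant. Both conditions hold for small normal graphs over analytic interfaces, with heights in a finite dimensional space of analytic functions.

\subsection{Lipschitz stability}

\begin{theorem}\label{smooth}
Let $\{\sigma_p\}$ be an analytic family, $\mathcal K\subset\Theta$ a compact set and $k\ge0$ an integer. There are $C$ and $M$ with the following property. For all $p,q\in\mathcal K$ there is a diffeomorphism $\Phi$ of $\overline\Omega$, with $\Phi|_\Sigma=\mathrm{id}$ and $\|\Phi\|_{C^{k+1}}+\|\Phi^{-1}\|_{C^{k+1}}\le C$, such that
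\begin{equation}\label{main}
\|\sigma_p-\Phi^*\sigma_q\|_{C^k(\overline\Omega)}\le C\,|\Lambda_{\sigma_p}-\Lambda_{\sigma_q}|_M.
\end{equation}
\end{theorem}

\begin{theorem}\label{layers}
Suppose that $\Sigma$ has a point $y_0$ with no flat neighbourhood in $\Sigma$. For every compact set of parameters $(p,A)$ of a layered family there are $C$ and $M$ such that, on that set,
\[
|p-p'|+\sum_i|A_i-A_i'|\le C\,|\cN_{\sigma_{p,A}}-\cN_{\sigma_{p',A'}}|_M.
\]
In particular, the Hausdorff distance between corresponding interfaces obeys the same bound.
\end{theorem}

\begin{theorem}\label{linear}
Let $\sigma$ be a piecewise $C^\infty$ conductivity, $h$ a piecewise $C^1$ symmetric matrix field, and $y_0\in\Sigma$. If the derivative of $\Lambda$, or of $\cN$, at $\sigma$ in the direction $h$ vanishes, then $h$ has a gauge field $X$ in $\Omega$ which vanishes on $\Sigma$ near $y_0$.

The kernel of the derivative of $\Lambda$ consists exactly of those $h$ which have a gauge field vanishing on $\Sigma$ and tangent to $\partial\Omega$.
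\end{theorem}

\begin{remark}\label{example}
The map $\Phi$ cannot be omitted in \eqref{main}. In the unit ball take $X=(1-|x|^2)e_1$ and $\sigma_s=\mathrm{Id}+s\Lie_X\mathrm{Id}$, which is affine in $x$. Then $\|\sigma_s-\sigma_0\|_\infty$ has order $|s|$, whereas $\Lambda_{\sigma_s}-\Lambda_{\sigma_0}=O(s^2)$.
\end{remark}

The constants $C$ and $M$ come from compactness and are not explicit. We use two uniqueness theorems.
\begin{itemize}
\item[(U1)] \cite[Theorem 1.1 and Corollary 1.2]{O}. If $\sigma,\sigma'$ are conductivities in $C^\infty(\overline\Omega)$ and $\Lambda_\sigma=\Lambda_{\sigma'}$, then $\sigma=\Phi^*\sigma'$ for a smooth diffeomorphism $\Phi$ of $\overline\Omega$ with $\Phi|_\Sigma=\mathrm{id}$.
\item[(U2)] \cite[Theorem 2.1]{AdHGS}, applied on a small connected neighbourhood of $y_0$. In the setting of Theorem \ref{layers}, $\cN_{\sigma_{p,A}}$ determines the interfaces and the matrices $A_i$.
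\end{itemize}
The preprint \cite{O} is needed only for Theorem \ref{smooth}, and only through (U1).

\section{Continuation of a kernel up to the diagonal}\label{kernel}

In this section and the next, $\sigma$ is smooth on an open set $U$, and $v$ is called \emph{harmonic} if $Pv=0$. We fix a symmetric fundamental solution $G(x,y)$ of $P$ on $U\times U$ and a symmetric matrix $H$ of Radon measures on $U$. We put $Lv=\dv(H\nabla v)$. The two sections prove the following result.

\begin{proposition}\label{local}
Let $W\subset U$ be an open ball with $0\in\partial W\cap U$, and let $H=0$ in $W$. Suppose that a distribution $K$ on $U\times W$ vanishes on $W\times W$ and satisfies
\begin{equation}\label{system}
P_xK=L_xG,\qquad P_yK=0.
\end{equation}
Then, near $0$, $H=\Lie_X\sigma$ for a vector distribution $X$ which vanishes in $W$.
\end{proposition}

By a \emph{solution} we mean a distribution which satisfies \eqref{system} on an open set disjoint from the diagonal. Extending $K$ by zero to $W\times U$, we have a solution on $(U\times W)\cup(W\times U)$ minus the diagonal. The difference of two solutions is annihilated by the elliptic operator $P_x+P_y$. Hence solutions have the unique continuation property.

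If $E,E'\Subset U$ have disjoint closures, there is a particular solution near $\overline E\times\overline{E'}$. It is obtained by applying $G$, in the variable $x$, to $\chi(x)L_xG(x,y)$, where $\chi=1$ near $\overline E$ and $\chi=0$ near $\overline{E'}$. Thus every solution is smooth in $y$, with values in distributions in $x$.

We say that open sets $E_1,E_*\subset E_2$ form a \emph{triple with exponent $\theta$} if
\[
\|v\|_{L^2(E_*)}\le C\|v\|_{L^2(E_1)}^\theta\|v\|_{L^2(E_2)}^{1-\theta}\qquad\text{for all $v$ harmonic in }E_2.
\]
By the usual propagation of smallness, this holds with some $\theta>0$ if $E_2$ is connected, $E_1\neq\emptyset$ and $E_*\Subset E_2$.

We call $\varphi$ a \emph{Carleman weight} at $0$ if $\varphi(0)=0$, $d\varphi(0)\ne0$ and, for some metric conformal to $g$,
\[
\Hess\varphi(\xi,\xi)+\Hess\varphi(\omega,\omega)>0\quad\text{at }0,
\]
where $\omega=\nabla\varphi/|\nabla\varphi|$ and $\xi\perp\omega$ is any unit vector. Then $\|e^{\tau\varphi}v\|_{L^2}\le C\|e^{\tau\varphi}Pv\|_{L^2}$ for large $\tau$ and smooth $v$ supported near $0$ \cite[Theorem 8.3.1]{Ho}.

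\begin{lemma}\label{three}
Let $\varphi$ be a Carleman weight at $0$, $B$ a sufficiently small ball centred at $0$, and $a,b>0$. Let $E_1\subset E_2$ be open sets with
\[
\{\varphi\ge-b\}\cap\overline B\subset E_2,\qquad(\{\varphi\ge a\}\cap\overline B)\cup(\{\varphi\ge-b\}\cap\partial B)\subset E_1.
\]
If $0<\theta<b/(a+b)$ and $\delta>0$ is small, then $E_1$, $E_2$ and $E_*=\{\varphi>-\delta\}\cap B$ form a triple with exponent $\theta$.
\end{lemma}

\begin{proof}
Choose $\chi\in C_c^\infty(E_2)$, equal to $1$ near $\{-b\le\varphi\le a\}\cap\overline B$ and supported so close to this set that
\[
\supp\nabla\chi\subset(E_1\cap\{\varphi<a+\delta\})\cup\{\varphi<-b+\delta\}.
\]
The Carleman estimate for $\chi v$ and Caccioppoli's inequality give
\[
\|v\|_{L^2(E_*)}\le C\big(e^{\tau(a+2\delta)}\|v\|_{L^2(E_1)}+e^{-\tau(b-2\delta)}\|v\|_{L^2(E_2)}\big).
\]
It remains to optimize in $\tau$.
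\end{proof}

\begin{lemma}\label{cross}
Let $(E_1,E_2,E_*)$ and $(E_1',E_2',E_*')$ be triples with exponents $\theta+\theta'>1$. Suppose that $E_2,E_2'\Subset U$ have disjoint closures, that $E_2$ is connected and that $\emptyset\neq E_1\Subset E_2$. Let $K$ be a solution near $(\overline{E_2}\times\overline{E_1'})\cup(\overline{E_1}\times\overline{E_2'})$. Then some solution on $E_*\times E_*'$ equals $K$ on $E_*\times(E_*'\cap E_1')$. The same holds with the two variables interchanged.
\end{lemma}

\begin{proof}
After subtracting a particular solution, we may assume that $K$ is harmonic in each variable, which is a symmetric condition. Consider the restriction map from harmonic functions in $L^2(E_2)$ to $L^2(E_1)$. It is injective. Its singular values $s_j$ decay faster than any power of $j$, since it factors through every Sobolev space on an intermediate domain. Let $e_j$ be the corresponding orthonormal basis, so that $\int_{E_1}e_ie_j=s_j^2\delta_{ij}$. The functions
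\[
k_j(y)=s_j^{-2}\int_{E_1}K(x,y)e_j(x)\,dx
\]
are harmonic in $E_2'$, with $\|k_j\|_{L^2(E_2')}\le C/s_j$. For $y\in E_1'$ they are the Fourier coefficients of $K(\cdot,y)$ in $L^2(E_2)$, so $\|k_j\|_{L^2(E_1')}\le C$. Therefore
\[
\|e_j\|_{L^2(E_*)}\|k_j\|_{L^2(E_*')}\le Cs_j^{\theta+\theta'-1},
\]
and $\sum_je_j(x)k_j(y)$ converges to the required function.
\end{proof}

\begin{lemma}\label{tube}
Let $d$ be the distance of a complete metric of negative sectional curvature on a ball in $U$, conformal to $g$. Let $d(x_1,y_1)=R>0$. Then any solution defined on $\{d>R\}$ near $(x_1,y_1)$ extends to a neighbourhood of $(x_1,y_1)$.
\end{lemma}

\begin{proof}
Use normal coordinates at $x_1$ and at $y_1$, with last axes along $\nabla_xd$ and $\nabla_yd$. By the second variation formula there is $c>0$ such that
\[
d-R\ge x_n+y_n+5c(|x'|^2+|y'|^2)-O(|x|^3+|y|^3).
\]
The function $\varphi=x_n+5c|x'|^2-2c|x|^2$ is a Carleman weight. With $\varphi_0=\varphi+c|x|^2$ we have $d>R$ at all points near $(0,0)$, other than $(0,0)$, where $\varphi_0(x)+\varphi_0(y)\ge0$.

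Take small concentric balls $B\Subset B^1\Subset B^2$ and then a small $b>0$. Set
\[
E_1=\{\varphi_0>b\}\cap B^1,\qquad E_2=\{\varphi_0>-b\}\cap B^2.
\]
These sets are connected, because small balls are convex in coordinates which make $\varphi_0$ linear. Since $\varphi_0\ge\varphi+c'\varphi^2$ for some $c'>0$, Lemma \ref{three} applies with $a=b-c'b^2/2$. It gives an exponent $\theta>1/2$.

Do the same in the variable $y$. Lemma \ref{cross} gives a solution on a neighbourhood of a segment $\{(0,se_n):0\le s\le s_1\}$ which equals the given solution near the endpoint $s=s_1$. The segment lies in $\{d>R\}$ for $s>0$. By unique continuation the two solutions agree on $\{d>R\}$ near $(0,0)$.
\end{proof}

We now fix the geometry. Let $t_0$ be a defining function of $W$, negative in $W$, and put
\[
\tilde t=t_0+|x|^2,\qquad g_*=e^{-2A\tilde t}g,\qquad t=\tilde t-A'\tilde t^{\,2}.
\]
We have $\Hess_{g_*}\tilde t=\Hess_g\tilde t+2A\,d\tilde t^{\,2}-A|d\tilde t|_g^2\,g$. Hence $t$ is strictly $g_*$-concave near $0$ if first $A$ and then $A'$ are large. We pass to $g_*$-normal coordinates at $0$. Fix $\rho$ so small that in $B_{4\rho}=\{|x|<4\rho\}$ the balls centred at $0$ are $g_*$-convex, and
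\begin{equation}\label{geometry}
dt\ne0,\qquad\Hess_{g_*}t\le-cg_*,\qquad\{t\le0\}\setminus\{0\}\subset W.
\end{equation}
If $e_1,e_2$ are $g_*$-orthonormal, the sectional curvature of $e^{2u}g_*$ on their plane is at most
\begin{equation}\label{curvature}
e^{-2u}\big(C-\Hess_{g_*}u(e_1,e_1)-\Hess_{g_*}u(e_2,e_2)\big).
\end{equation}
The function $u_0=-\log(16\rho^2-|x|^2)$ satisfies $\Hess_{g_*}u_0\ge c\rho^{-2}g_*$. We decrease $\rho$ so that \eqref{curvature} is negative for $u=u_0$.

\begin{proposition}\label{diagonal}
Under the hypotheses of Proposition \ref{local}, there are $t_1>0$ and a solution on
\[
\{(x,y)\in B_{2\rho}\times B_{2\rho}:\ t(x)<t_1,\ x\ne y\}
\]
which vanishes for $x\in W$.
\end{proposition}

\begin{proof}
\emph{Step 1.} Let $E_*=\{\rho/2<|x|<3\rho\}$, let $E_2$ be a slightly larger annulus, and let $E_1\Subset E_*\cap W$ be a ball. They form a triple with some exponent $\theta>0$.

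Next apply Lemma \ref{three} to the weight $-t$, with $E_2'=B_{\rho/4}$. By \eqref{geometry} we can fix $b$ so that, for every $a>0$, the set $E_1'$ can be taken compactly inside $W$. For small $a$ we obtain an exponent $\theta'>1-\theta$ and a connected neighbourhood $E_*'$ of $0$ which meets $E_1'$.

Lemma \ref{cross} gives solutions on $E_*\times E_*'$ and on $E_*'\times E_*$. By unique continuation, first in one variable and then in the other, they agree with $K$ wherever $K$ was already defined. We still call the extension $K$. Put
\[
N=(B_{2\rho}\times B_{2\rho})\setminus(\overline{B_\rho}\times\overline{B_\rho}).
\]
If $K$ is not defined near $(x,y)\in\overline N$ and $x\ne y$, then both $x$ and $y$ lie in the compact set $\overline{B_{2\rho}}\setminus(W\cup E_*')$. Choose $t_1>0$ such that $t>t_1$ on this set.

\emph{Step 2.} Let $\beta\ge0$ be a smooth, convex, nonincreasing function which vanishes exactly on $[t_1,\infty)$. For $s\ge0$ the metric $e^{2u_0+2s\beta(t)}g_*$ on $B_{4\rho}$ is complete, and it has negative curvature by \eqref{geometry} and \eqref{curvature}. Its distance $d_s$ is continuous and nondecreasing in $s$.

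Let $R$ exceed the length, for $s=0$, of every $g_*$-geodesic segment in $\overline{B_{2\rho}}$. The set $\{t\ge t_1\}\cap\overline{B_{2\rho}}$ is $g_*$-convex, and the metric on it does not depend on $s$. By Step 1,
\begin{equation}\label{collar}
K\text{ is defined near }\overline N\cap\{d_s\ge R\}\text{ for every }s.
\end{equation}
Let $O_s=\{d_s>R\}\cap(B_{2\rho}\times B_{2\rho})$. We claim that for every $s$ there is a solution $K_s$ on $O_s$ which equals $K$ on $O_s\cap N$.

Such a solution is unique, because any point of $O_s$ can be joined to $N$ within $O_s$ by moving $y$ away from $x$ along a geodesic. Since $O_0=\emptyset$ and $O_s=\bigcup_{s'<s}O_{s'}$, it suffices to pass from $s$ to slightly larger values.

By Lemma \ref{tube}, $K_s$ extends to a ball around each point of the compact set $Z=\{d_s=R\}\cap(\overline{B_\rho}\times\overline{B_\rho})$. Let $\eta$ be so small that the $\eta$-ball around any point close to $Z$ lies in one of these balls. If the point is close enough to $Z$, this $\eta$-ball meets $O_s$. By unique continuation, the extensions therefore define a single solution $\tilde K$ near $Z$.

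The solution $\tilde K$ agrees with $K$ at the points of $N$ close to $Z$. Indeed, if $x\notin\overline{B_\rho}$, move $y$ a short distance away from $x$ until $O_s$ is reached. The path stays in $N$ and, by \eqref{collar}, in the domains of both solutions. If $y\notin\overline{B_\rho}$, move $x$ instead. Thus $K_s$, $\tilde K$ and $K$ together define $K_{s'}$ for $s'>s$ close to $s$. This proves the claim.

Finally, $d_s(x,y)\to\infty$ as $s\to\infty$ if $t(x)<t_1$ and $y\neq x$. For $x\in W$ the resulting solution vanishes when $y\notin\overline{B_\rho}$, and hence for all $y\ne x$.
\end{proof}

Let $K$ now denote the solution of Proposition \ref{diagonal}. If $v$ is harmonic in an open set $V\subset B_{2\rho}$, define a distribution $Tv$ on $V\cap\{t<t_1\}$ by
\[
Tv(x)=\int K(x,y)\,P(\chi v)(y)\,dy,
\]
where $\chi\in C_c^\infty(V)$ equals $1$ near the points $x$ under consideration. Since $P_yK=0$, this does not depend on $\chi$. So $T$ is linear and continuous, commutes with restriction to open subsets, and satisfies
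\begin{equation}\label{T}
PTv=Lv,\qquad Tv=0\text{ in }W.
\end{equation}

\section{An estimate on small spheres and the order of $T$}\label{spheres}

A local operator on harmonic functions may have infinite order. We exclude this for $T$ by bounding it on small balls by a power of the radius.

\subsection{The metrics and the operator on spheres}

Fix $\chi_1\in C_c^\infty(B_\rho)$ equal to $1$ near $0$. Let $t_*>0$ be small, with $4t_*<t_1$ and $\{t\le4t_*\}\cap\supp\nabla\chi_1\subset W$. For $\delta>0$ small in terms of $t_*$, define $\lambda>0$, $r$, $\kappa$ and $\hat g$ by
\[
\lambda+\delta\log\lambda=t-t_*,\qquad r=\lambda^4,\qquad\kappa=\lambda^3,\qquad\hat g=r^{-2}g_*.
\]
We work in $\mathcal M=B_\rho\cap\{t<4t_*\}$. There
\begin{equation}\label{lambda}
e^{-C/\delta}\le\lambda\le5t_*,\qquad\lambda\ge t_*/2\ \text{ if }t\ge\tfrac32t_*,\qquad\lambda\le e^{-t_*/(2\delta)}\ \text{ if }t\le\tfrac12t_*.
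\end{equation}
Until the end of Lemma \ref{coercive}, constants are independent of $t_*$ and $\delta$.

The function $u=-\log r$ satisfies $du/dt=-4/(\lambda+\delta)$. It is convex in $t$, and $|d^ju/dt^j|\le C_j\lambda^{-j}$ for $j\geq1$. From \eqref{geometry}, \eqref{curvature} and the identity $\Delta_{\hat g}t=r^2(\Delta_{g_*}t+(n-2)g_*(\nabla u,\nabla t))$ we get, for small $t_*$ and $\delta$,
\begin{equation}\label{negative}
\sec_{\hat g}\le-r^2,\qquad\Delta_{\hat g}t\le-cr^2,\qquad|dt|_{\hat g}\le Cr.
\end{equation}
Write $\hat g=w^{-4/(n-2)}g$ and $\hat v=wv$. Then $Pv$ is a nonzero multiple of $(\Delta_{\hat g}+b)\hat v$, where $b=-w^{-1}\Delta_{\hat g}w$.

Near any point $x_1$, in the coordinates $(x-x_1)/\lambda(x_1)$, the metric $\kappa(x_1)^2\hat g$ is uniformly elliptic on a ball of fixed size. There it is bounded in $C^\infty$, and so is the function $\kappa(x_1)^{-2}b$. Consequently, in $\hat g$-normal coordinates at $x$ and on the ball of radius $2$, the pair $(\hat g,b)$ differs from the Euclidean pair $(\mathrm{Id},0)$ by $O(\kappa^2)$ in $C^\infty$. Each covariant derivative with respect to the centre $x$ gains a further factor $\kappa$. In particular, the Dirichlet problem on the unit balls $\hat B(x,1)$ is uniquely solvable.

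Let $S_x$ be the unit sphere of $\hat g$ in the tangent space at $x$, and let $\|\cdot\|_s$ be the norm of $H^s(S_x)$. For functions $\mu(x,\omega)$, $\omega\in S_x$, let $\nabla_j$ be the horizontal covariant derivatives in an orthonormal frame, and $\Delta=\sum\nabla_j\nabla_j$. Integrals in $x$ refer to the volume of $\hat g$, and $\|\cdot\|$ is the $L^2$ norm in $(x,\omega)$.

Let $\cO^m_a$ be the class of tensor fields, with values in pseudodifferential operators of order $m$ on $S_x$, whose $j$-th covariant derivatives are $O(\kappa^{a+j})$ in every seminorm, for all $j\ge0$.

Suppose that $(\Delta_{\hat g}+b)\hat v=0$ near the closure of $\hat B(x,1)$, and put $v^\sharp(x,\omega)=\hat v(\exp_x\omega)$. Then $\nabla_jv^\sharp$ is the derivative of $\hat v$ along the value at time $1$ of the Jacobi field with initial data $(e_j,0)$. In normal coordinates this vector is $e_j+O(\kappa^2)$. The radial derivative of $\hat v$ is given by the Dirichlet-to-Neumann map of the ball, a pseudodifferential operator of order one which depends smoothly on the coefficients. Hence
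\[
\nabla_jv^\sharp=\tilde A_jv^\sharp,\qquad\tilde A_j-A_j\in\cO^1_2.
\]
Here $A_j$ is the Euclidean operator, which sends the restriction of a harmonic polynomial $\mathsf p$ to the restriction of $\partial_j\mathsf p$. The family $(A_j)$ is parallel, and $\sum A_j^2=0$. Differentiating twice we find
\begin{equation}\label{defP}
(\Delta_{\hat g}+b)\int_{S_x}\mu\,v^\sharp\,d\omega=\int_{S_x}(\cP\mu)\,v^\sharp\,d\omega,\qquad\cP=\sum_j(\nabla_j+\tilde A_j^*)^2+b.
\end{equation}
Expanding the square gives
\begin{equation}\label{splitP}
\cP=\Delta+2Y+E,\qquad Y=\sum_jA_j^*\nabla_j,\qquad E\in\cO^1_2\nabla+\cO^2_2.
\end{equation}

\subsection{The coercive estimate}

\begin{lemma}\label{pestov}
For real smooth $\mu$ with compact support over $\mathcal M$,
\[
\|Y\mu\|^2-\|Y^*\mu\|^2\ge c\int\big(\|\nabla\mu\|_{1/2}^2+r^2\|\mu\|_{3/2}^2\big).
\]
\end{lemma}

\begin{proof}
The operator $Y$ raises the degree of spherical harmonics by one, and $Y^*=-\sum A_j\nabla_j$ lowers it by one. So we may assume that $\mu$ has degree $k$. Put $\ell=2k+n-2$.

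For a homogeneous harmonic polynomial $\mathsf p(z)$ of degree $k$, the polynomial $z_i\mathsf p-\ell^{-1}|z|^2\partial_i\mathsf p$ is harmonic. Thus the component of degree $k-1$ of $\omega_i\mathsf p$ is $\ell^{-1}A_i\mathsf p$. It follows that
\[
\|Y^*\mu\|\le\ell\,\|\nabla\mu\|,\qquad A_i^*\mathsf p=(\ell+2)\big(z_i\mathsf p-\ell^{-1}|z|^2\partial_i\mathsf p\big).
\]
Differentiating the last formula we obtain, in degree $k$,
\[
A_jA_i^*=(\ell+2)(\delta_{ij}+\Gamma_{ij})+(1-4\ell^{-2})A_j^*A_i,\qquad\Gamma_{ij}=z_i\partial_j-z_j\partial_i.
\]
Therefore
\[
\|Y\mu\|^2-\|Y^*\mu\|^2=(\ell+2)\Big(\|\nabla\mu\|^2+\sum_{i,j}\langle\Gamma_{ij}\nabla_i\mu,\nabla_j\mu\rangle\Big)-4\ell^{-2}\|Y^*\mu\|^2.
\]
Let $\xi$ be the gradient of $\mu$ on the sphere and $\hat R$ the curvature of $\hat g$, so that $[\nabla_i,\nabla_j]\mu=-\hat R(e_i,e_j)\omega\cdot\xi$. Integration by parts and \eqref{negative} give
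\[
\sum_{i,j}\langle\Gamma_{ij}\nabla_i\mu,\nabla_j\mu\rangle=-\frac12\sum_{i,j}\langle[\nabla_i,\nabla_j]\mu,\Gamma_{ij}\mu\rangle=-\iint\hat R(\omega,\xi)\xi\cdot\omega\ge k(k+n-2)\|r\mu\|^2.
\]
For $k\ge1$ the claim follows, because $\ell+2-4\ge(k+1)/2$. For $k=0$ the left side of the claim equals $n\|\nabla\mu\|^2$, and \eqref{negative} gives
\[
c\|r\mu\|^2\le-\iint\mu^2\Delta_{\hat g}t\le C\|r\mu\|\,\|\nabla\mu\|.\qedhere
\]
\end{proof}

\begin{lemma}\label{coercive}
If $t_*$ is small, then $\|r\mu\|\le C\|\cP\mu\|$ for all smooth $\mu$ with compact support over $\mathcal M$.
\end{lemma}

\begin{proof}
We have $\|\cP\mu\|^2\ge\|\cP\mu\|^2-\|\cP^*\mu\|^2=\langle[\cP^*,\cP]\mu,\mu\rangle$. We expand the commutator by \eqref{splitP}, using three rules.
\begin{itemize}
\item Commuting $\nabla$ with a coefficient in $\cO^m_a$ gives a coefficient in $\cO^m_{a+1}$, and commuting it with $A_j$ gives zero.
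\item Commuting two derivatives gives a curvature term in $\cO^1_2$.
\item The commutator of scalar operators of orders $m$ and $m'$ on the sphere has order $m+m'-1$.
\end{itemize}
Since $E^*$ has the same form as $E$, these rules give
\begin{align*}
[\Delta,Y]&\in\cO^2_2\nabla+\cO^2_3,&[\Delta,E]&\in\cO^1_3\nabla^2+\cO^2_3\nabla+\cO^2_4,\\
[Y^*,E]&\in\cO^1_2\nabla^2+\cO^2_2\nabla+\cO^3_3,&[E^*,E]&\in\cO^1_4\nabla^2+\cO^2_4\nabla+\cO^3_4.
\end{align*}
Apart from $4[Y^*,Y]$, every term of $[\cP^*,\cP]$ is a multiple of one of these or of its adjoint. Integrate by parts once in the terms containing $\nabla^2$. The total contribution of the four types is then at most
\[
C\int\big(\kappa^2\|\nabla\mu\|_{1/2}^2+\kappa^2\|\nabla\mu\|_{1/2}\|\mu\|_{3/2}+\kappa^3\|\mu\|_{3/2}^2\big)
\le C'\int\big(\kappa\|\nabla\mu\|_{1/2}^2+\kappa^3\|\mu\|_{3/2}^2\big).
\]
Now $\kappa=\lambda^3$, $\kappa^3=\lambda r^2$ and $\lambda\le5t_*$. So this error is absorbed by Lemma \ref{pestov} when $t_*$ is small.
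\end{proof}

\subsection{Proof of the local result}

From now on $t_*$ is fixed.

\begin{lemma}\label{polynomial}
There are a neighbourhood $U_1$ of $0$ and constants $C,m$ such that
\[
|\langle Tv,\eta\rangle|\le Cs^{-m}\sup|\eta|\,\sup\{|v(y)|:\operatorname{dist}(y,\supp\eta)\le s\}
\]
for all small $s>0$, all $\eta\in C_c^\infty(U_1)$, and all $v$ harmonic near the set in the last supremum.
\end{lemma}

\begin{proof}
Call a quantity \emph{moderate} if it is $O(e^{C/\delta})$ for some $C$. Let $\varepsilon=e^{-C_0/\delta}$, with $C_0$ so large that $\varepsilon/\inf_{\mathcal M}r\to0$ as $\delta\to0$.

We first remove the roughness of $H$. Let $G_\varepsilon$ have kernel $G(x,z)\zeta((x-z)/\varepsilon)$, where $\zeta\in C_c^\infty(B_1)$ equals $1$ near $0$. Then $PG_\varepsilon=\mathrm{Id}+R_\varepsilon$, where $R_\varepsilon$ has a smooth kernel supported in $|x-z|\le\varepsilon$, each derivative of which is moderate. Put $T_\varepsilon=T-G_\varepsilon L$. By \eqref{T},
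\begin{equation}\label{Teps}
PT_\varepsilon v=-R_\varepsilon Lv.
\end{equation}
So $T_\varepsilon v$ is smooth, and its value at $x$ depends continuously on the restriction of $v$ to $\hat B(x,1/2)$. Inserting the Poisson formula of $\hat B(x,1)$, we obtain a smooth density $\mu$ with
\begin{equation}\label{density}
w(x)\,T_\varepsilon v(x)=\int_{S_x}\mu(x,\omega)\,v^\sharp(x,\omega)\,d\omega.
\end{equation}
The traces $v^\sharp(x,\cdot)$ of solutions defined near the closed ball are dense in $L^2(S_x)$. By \eqref{defP} and \eqref{Teps}, $\cP\mu$ is therefore the density which represents $v\mapsto R_\varepsilon Lv(x)$, up to a moderate factor. Interior estimates for $v$ show that $\sup|\cP\mu|$ is moderate.

Let $\chi=\chi_1\chi_2(t)$, where $\chi_2=1$ for $t\le2t_*$ and $\chi_2=0$ for $t\ge3t_*$. The support of $\nabla\chi$ is the union of a compact subset of $W$ and a subset of $\{2t_*\le t\le3t_*\}$. Near the first set, $\mu=0$ for small $\delta$.

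Near the second set, by \eqref{lambda}, the radius $r$ is bounded below and $\hat g$ is bounded in $C^\infty$, uniformly in $\delta$. For $v$ harmonic and bounded by $1$ on a ball of fixed size, $T_\varepsilon v$ is moderate in a fixed negative Sobolev norm on a smaller ball. By \eqref{Teps} and elliptic regularity it is then moderate in $C^1$. Applying this to the Poisson kernel and its derivatives, we see that $\mu$ is moderate in $C^1$ there.

It follows that $\|\cP(\chi\mu)\|$ is moderate. By Lemma \ref{coercive}, so is $\|\chi\mu\|$.

Choose $U_1\Subset\{t<t_*/2\}$ on which $\chi=1$. By \eqref{lambda}, for $x\in U_1$ the ball $\hat B(x,1)$ lies within distance $s=C_1e^{-2t_*/\delta}$ of $x$. So \eqref{density} proves the required estimate for $T_\varepsilon$, because a moderate quantity is $O(s^{-m})$ for some $m$. The estimate also holds for $G_\varepsilon L$, since $\langle G_\varepsilon Lv,\eta\rangle=-\int H\nabla v\cdot\nabla G_\varepsilon^t\eta$ and $2\varepsilon\le s$. As $\delta\to0$, $s$ takes all small values.
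\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
We use Bers' theorem \cite{Be}: every homogeneous harmonic polynomial for the coefficients frozen at a point is the leading term of a harmonic function near that point. Hence, for each $k$, the $k$-jets of harmonic functions form a smooth vector bundle. The trace-free symmetric parts of the $g$-covariant derivatives $\nabla^jv$, $j\le k$, are free coordinates on its fibres.

Fix $k\ge m+n$. Choose harmonic functions $v_i$ whose $k$-jets form a frame of this bundle near $0$. For harmonic $v$, the $k$-jet of $v$ at $x'$ is that of $\sum a_i(x')v_i$, where each $a_i$ is obtained from $v$ by a differential operator with smooth coefficients.

Let $\zeta_s$ be a mollifier at scale $s$. Apply Lemma \ref{polynomial} to $v-\sum a_i(x')v_i$ and to the test function $\eta\,\zeta_s(\cdot-x')$, and integrate in $x'$. This gives
\[
\langle Tv,\eta\rangle=\sum_i\langle Tv_i,(a_i*\zeta_s)\eta\rangle+O(s^{k+1-m-n}).
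\]
Letting $s\to0$ we get $Tv=\sum a_iTv_i$. Thus, on a ball around $0$,
\[
Tv=\sum_{j\le k}Q_j\cdot\nabla^jv,
\]
where the $Q_j$ are trace-free symmetric tensor distributions which vanish in $W$.

If $k\ge2$, compare the terms of order $k+1$ in $PTv=Lv$. They show that the trace-free symmetric part of $\nabla Q_k$ vanishes. This equation has injective symbol, so $Q_k$ is a smooth trace-free conformal Killing tensor. On a connected manifold of dimension at least three, such a tensor is determined by a finite jet at one point \cite[Theorem 1.1]{DS}. Hence $Q_k=0$.

By descending induction, $Tv=X\cdot\nabla v+Q_0v$. Taking $v=1$ gives $PQ_0=0$, and so $Q_0=0$ by unique continuation.

By \eqref{divJ}, $P(X\cdot\nabla v)=\dv((\Lie_X\sigma)\nabla v)$ for harmonic $v$, and this extends by continuity to distributions $X$. Therefore $\dv((H-\Lie_X\sigma)\nabla v)=0$ for all harmonic $v$. The terms of second order give $H-\Lie_X\sigma=\alpha\sigma$ for a scalar distribution $\alpha$. The terms of first order then give $\nabla\alpha=0$. Since $\alpha=0$ in $W$, the proof is complete.
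\end{proof}

\section{The kernel of the linearized map}\label{global}

\begin{lemma}\label{killing}
Let $V$ be a bounded connected Lipschitz domain and $\sigma\in C^\infty(\overline V)$ a conductivity. Let $X$ be a vector distribution in $V$ with $\Lie_X\sigma=h\in C^1(\overline V)$.
\begin{itemize}
\item[i)] $X\in C^1(\overline V)$. If $h\in H^m(V)$, $m\ge1$, then $\|X\|_{H^{m+1}}\le C(\|h\|_{H^m}+\|X\|_{H^m})<\infty$.
\item[ii)] If $h=0$ and $X$ vanishes on an open set or on a smooth piece of $\partial V$, then $X=0$.
\item[iii)] If $\sigma$ and $h$ are constant, then $X$ is affine.
\end{itemize}
\end{lemma}

\begin{proof}
Since $n\ge3$, $h$ determines the Lie derivative $k=\Lie_Xg$ by an invertible pointwise linear map. We have the classical identity
\[
2\nabla_a\nabla_bX_c=\nabla_ak_{bc}+\nabla_bk_{ac}-\nabla_ck_{ab}+(\text{curvature})\cdot X.
\]
By bootstrapping, $X\in C^2(V)$. The pair $(X,\nabla X)$ solves a linear differential equation with bounded coefficients along every path. These facts give i), iii) and the first case of ii). In the second case of ii), $\nabla X$ is skew and has rank at most one on the piece of boundary, so it vanishes there.
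\end{proof}

Assume the hypothesis of Theorem \ref{linear}. Take a small ball $B_0$ centred at $y_0$, away from $S$, with $\partial\Omega\cap\overline{B_0}\subset\Sigma$. Put
\[
\Sigma_0=\partial\Omega\cap B_0,\qquad D_0=B_0\setminus\overline\Omega,\qquad\tilde\Omega=\Omega\cup B_0.
\]
Extend $\sigma$ smoothly to $D_0$, and extend $h$ by zero. We add $\Sigma_0$ to the interface $S$, and call the components of $\tilde\Omega\setminus S$ \emph{cells}. We also add to $P$ a potential $\gamma\in C_c^\infty(D_0)$, $\gamma\ge0$, $\gamma\not\equiv0$.

Let $G$ be the inverse of $P$ on $H_0^1(\tilde\Omega)$ in the case of $\Lambda$, and on $H^1(\tilde\Omega)$ in the case of $\cN$. Solutions with smooth data are piecewise smooth. Unique continuation holds in connected open subsets of $\tilde\Omega$, because a solution which vanishes on one side of $S$ has zero Cauchy data on the other.

Let $\mathcal S=\{GF:F\in C_c^\infty(D_0)\}$. For $u=GF$ put $\dot u=G\dv(h\nabla u)$, so that
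\begin{equation}\label{dot}
\int\dot u\,F'=-\int h\nabla u\cdot\nabla GF'.
\end{equation}
The elements of $\mathcal S$ restrict to solutions in $\Omega$ whose voltage, respectively current, has compact support in $\Sigma$. By \eqref{derivative} and density,
\begin{equation}\label{start}
\dot u=0\quad\text{in }D_0\quad\text{for all }u\in\mathcal S.
\end{equation}

The gradients of the elements of $\mathcal S$ span $\R^n$ at each $x\in\Omega\setminus S$. Indeed, if $\xi$ is orthogonal to them, then $\xi\cdot\nabla_xG(x,\cdot)$ vanishes in $D_0$, and hence away from $x$. This function is locally integrable, and $P$ maps it to $-\xi\cdot\nabla\delta_x$. So $\xi=0$.

Let $X$ be a gauge field for $h$ on an open set $V$, with $X=0$ in $V\cap D_0$, and let $u=GF$ with $F\in C_c^\infty(\tilde\Omega\setminus S)$. Then $X\cdot\nabla u=X_T\cdot\nabla u+(X\cdot\nu)j_u/\sigma_\nu$ does not jump across $S$. Integrate \eqref{divJ} with $v$ compactly supported in $V$, piecewise smooth, and satisfying the transmission conditions. Such $v$ are dense in $H^1_0(V)$, and so
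\begin{equation}\label{Xu}
P(X\cdot\nabla u)=\dv(h\nabla u)+\dv(FX)\quad\text{in }V.
\end{equation}
If $V$ is connected and contains $D_0$, then \eqref{start} and unique continuation give
\begin{equation}\label{transport}
\dot u=X\cdot\nabla u\quad\text{in }V\quad\text{for all }u\in\mathcal S.
\end{equation}
In particular, any two such fields agree where both are defined. So there is a largest connected open set $V_0\supset D_0$ which carries a gauge field $X$ vanishing in $D_0$.

\begin{lemma}\label{crossing}
Let $B\Subset\tilde\Omega$ be a ball centred at $x_0\notin D_0$, divided into two parts $B^\pm$ by a smooth hypersurface $\Gamma\ni x_0$. Suppose that each of $B^\pm$ lies in a cell and that $B^-\subset V_0$. Then $x_0\in V_0$.
\end{lemma}

\begin{proof}
Shrink $B$ so that it misses $\supp\gamma$ and $X$ is $C^1$ on $\overline{B^-}$ (Lemma \ref{killing}). Let $\nu$ point into $B^+$.

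\emph{Step 1: a symmetric identity.} For $F,F'\in L^2(B^-)$, $u=GF$ and $u'=GF'$, we claim that
\begin{equation}\label{symmetric}
\int h\nabla u\cdot\nabla u'+\int(X\cdot\nabla u)F'+\int(X\cdot\nabla u')F=0.
\end{equation}
By continuity we may take $F,F'\in C_c^\infty(B^-)$. By \eqref{Xu}, the function $z=\dot u-X\cdot\nabla u+G\dv(FX)$ solves $Pz=0$ in $V_0$. For $F''\in C_c^\infty(D_0)$ and $u''=GF''$, formulas \eqref{dot} and \eqref{transport} give
\[
\int zF''=\int(\dot u''-X\cdot\nabla u'')F=0.
\]
So $z=0$ in $D_0$, and hence in $V_0$. The identity $\int zF'=0$ is \eqref{symmetric}.

\emph{Step 2: removal of the gauge field on one side.} Let $\chi\in C_c^\infty(B)$ equal $1$ on a smaller ball $B'$ centred at $x_0$. Let $h'=h-\Lie_{\chi X}\sigma$ in $B^-$, and $h'=h$ elsewhere. Then $h'=0$ in $B^-\cap B'$.

The transmission conditions express $\nabla u^-$ linearly in terms of $\nabla u^+$. So there is a continuous symmetric matrix $\mathsf b$ on $\Gamma$ such that
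\[
J_{\chi X}(u,u')^-\cdot\nu=\mathsf b\nabla u^+\cdot\nabla u'^+
\]
whenever $u,u'$ satisfy these conditions. Define
\[
\mathcal B(u,u')=\int_{\tilde\Omega}h'\nabla u\cdot\nabla u'+\int_\Gamma\mathsf b\nabla u^+\cdot\nabla u'^+\,dS.
\]
Suppose that $u=GF$ and $u'=GF'$ are smooth up to $\Gamma$ from both sides, with $F,F'\in L^2(B^-\cap B')$. Integrating \eqref{divJ} for $\chi X$ over $B^-$ and using \eqref{symmetric}, we get $\mathcal B(u,u')=0$.

\emph{Step 3: removal of the jump of $\sigma$.} Change $\sigma$ only on a part of $B^-$ compactly contained in $B'$. In this way we obtain a conductivity $\tilde\sigma$ which is smooth up to $\Gamma$ from both sides, and smooth in a ball $U\subset B'$ centred at $x_0$. Let $\tilde G$ be its Green operator. Let $W\subset U\cap B^-$ be a ball tangent to $\Gamma$ at $x_0$.

Let $F\in C_c^\infty(W)$ and $\tilde u=\tilde GF$. Choose $\vartheta$ smooth on $\overline{B^-}$, supported in $B'$ and zero elsewhere, such that
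\[
\vartheta=0,\qquad\sigma\nabla(\tilde u+\vartheta)\cdot\nu=\tilde\sigma\nabla\tilde u\cdot\nu\qquad\text{on the negative side of }\Gamma.
\]
Then $u=\tilde u+\vartheta$ is of the kind considered in Step 2, and $\mathcal B$ does not distinguish $u$ from $\tilde u$. Hence the distribution $K$ on $U\times W$ defined by
\[
\langle K,F\otimes F'\rangle=-\mathcal B(\tilde GF,\tilde GF')
\]
vanishes on $W\times W$. Taking $F$ or $F'$ of the form $-\dv(\tilde\sigma\nabla\eta)$, with $\eta$ a test function, we see that $K$ satisfies \eqref{system} for $\tilde\sigma$, with $H=h\chi_{B^+}+\mathsf b\,dS$.

\emph{Step 4: conclusion.} By Proposition \ref{local}, $H=\Lie_{X'}\tilde\sigma$ near $x_0$, with $X'=0$ in $W$. By Lemma \ref{killing}, $X'$ vanishes on the negative side. On the positive side it equals a field $X^+$ which is $C^1$ up to $\Gamma$.

The distribution $X'-X^+\chi_{B^+}$ is supported in $\Gamma$, and its Lie derivative is a measure. Suppose that it is not zero, and let $Z\delta_\Gamma^{(j)}$ be its layer of highest order. Then its Lie derivative contains the term
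\[
\big((Z\cdot\nu)\tilde\sigma-Z\otimes\tilde\sigma\nu-\tilde\sigma\nu\otimes Z\big)\delta_\Gamma^{(j+1)}.
\]
The matrix in parentheses vanishes only for $Z=0$, a contradiction. So $X'=X^+\chi_{B^+}$.

Comparing the simple layers in $H=\Lie_{X'}\tilde\sigma$, we get $\mathsf b\nabla u^+\cdot\nabla u'^+=J_{X^+}(u,u')^+\cdot\nu$. Thus $X$ on the negative side and $X^+$ on the positive side satisfy the conditions of Definition \ref{gauge} across $\Gamma$. If $x_0\notin S$, these conditions say that the field is continuous, and then it is $C^1$ by Lemma \ref{killing}.

We have obtained a gauge field on a ball around $x_0$. By \eqref{Xu} and unique continuation it satisfies \eqref{transport} on this ball. So it agrees with $X$ on the intersection with $V_0$, and $x_0\in V_0$ by maximality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
Suppose that $V_0$ meets a cell without containing it. Then some ball contained in both has a boundary point in the cell and outside $V_0$. This contradicts Lemma \ref{crossing}. So each cell is either contained in $V_0$ or disjoint from it. A point of $\partial V_0\cap\tilde\Omega$ would then lie on $S$, with one side in $V_0$, again contradicting Lemma \ref{crossing}. Hence $V_0=\tilde\Omega$.

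By Lemma \ref{killing}, $X$ is $C^1$ up to $\partial\Omega$. The conditions of Definition \ref{gauge} on $\Sigma_0$ give $X=0$ there. This proves the first assertion.

Consider now the case of $\Lambda$. For any gauge field $X$ and $f,f'\in C_c^\infty(\Sigma)$, formula \eqref{divJ} gives
\begin{equation}\label{boundary}
\int_\Omega h\nabla u_f\cdot\nabla u_{f'}=\int_{\partial\Omega}J_X(u_f,u_{f'})\cdot\nu.
\end{equation}
The right side is zero if $X$ vanishes on $\Sigma$ and is tangent to $\partial\Omega$.

Conversely, let $h$ be in the kernel, and let $X$ be the field found above. Take $f'\in C_c^\infty(\Sigma_0)$. On $\Sigma_0$ we have $X=0$, and on the rest of $\partial\Omega$ the gradient of $u_{f'}$ is normal. So \eqref{boundary} becomes
\[
\int_{\partial\Omega}(X\cdot\nabla u_f)\,j_{u_{f'}}=0.
\]
By Green's formula, the solution with trace $X\cdot\nabla u_f$ has zero Cauchy data on $\Sigma_0$. Hence $X\cdot\nabla u_f=0$ on $\partial\Omega$ for every $f\in C_c^\infty(\Sigma)$.

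For $0\ne f\in C_c^\infty(\Sigma_0)$, the normal derivative of $u_f$ is nonzero on a dense subset of $\partial\Omega\setminus\overline{\Sigma_0}$. Therefore $X$ is tangent to $\partial\Omega$. Then $X\cdot\nabla f=0$ for all $f\in C_c^\infty(\Sigma)$, and so $X=0$ on $\Sigma$.
\end{proof}

\section{Stability of the conductivity}\label{stability}

\subsection{Smooth conductivities}

By compactness, it suffices to prove Theorem \ref{smooth} near each pair $(p_0,q_0)\in\mathcal K\times\mathcal K$. Put
\[
F_{ij}(p,q)=\langle(\Lambda_{\sigma_p}-\Lambda_{\sigma_q})f_i,f_j\rangle.
\]
If some $F_{ij}(p_0,q_0)\ne0$, then \eqref{main} holds nearby with $\Phi=\mathrm{id}$. Otherwise (U1) gives $\Phi_0$ with $\sigma_{p_0}=\Phi_0^*\sigma_{q_0}$. In that case we put $\tau_q=\Phi_0^*\sigma_q$, so that $\Lambda_{\tau_q}=\Lambda_{\sigma_q}$.

We first select one change of variables for each nearby pair. Fix $m>k+1+n/2$. Let $\mathcal X$ be the Hilbert space of $H^{m+1}$ vector fields on $\Omega$ which vanish on $\Sigma$ and are tangent to $\partial\Omega$. Choose an auxiliary metric for which $\partial\Omega$ is totally geodesic, and put $\Psi_X(x)=\exp_xX(x)$. For small $X\in\mathcal X$, the maps $\Psi_X$ are exactly the $H^{m+1}$ diffeomorphisms of $\overline\Omega$ near the identity which fix $\Sigma$.

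Since $\tau_q(x)$ is smooth, the map $(X,q)\mapsto\Psi_X^*\tau_q$ is $C^\infty$ with values in $H^m$. Its derivative in $X$ at $(0,q_0)$ is $X\mapsto\Lie_X\sigma_{p_0}$. By Lemma \ref{killing} and Rellich's theorem, this operator is injective with closed range. Let $\Pi:H^m\to\mathcal X$ be a bounded left inverse.

By the implicit function theorem, for $(p,q)$ near $(p_0,q_0)$ there is a unique small $X(p,q)\in\mathcal X$ such that
\begin{equation}\label{slice}
\Pi\mathcal D(p,q)=0,\qquad\text{where}\quad\mathcal D(p,q)=\sigma_p-\Psi_{X(p,q)}^*\tau_q.
\end{equation}
The map $\mathcal D$ is $C^\infty$ with values in $H^m$. It need not be analytic.

\begin{lemma}\label{curves}
There is a neighbourhood $\mathcal U$ of $(p_0,q_0)$ with the following property. Let $z(s)=(p(s),q(s))$ be a smooth curve in $\mathcal U$, and let $l\ge1$ be an integer. If $F_{ij}(z(s))=O(s^l)$ as $s\to0$ for all $i,j$, then $\|\mathcal D(z(s))\|_{H^m}=O(s^l)$.
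\end{lemma}

\begin{proof}
We first show that, near $(p_0,q_0)$, $\mathcal D$ vanishes wherever all the $F_{ij}$ vanish. Let $(p_a,q_a)\to(p_0,q_0)$ be a sequence of such points. By (U1), $\sigma_{p_a}=\Psi_a^*\tau_{q_a}$ with $\Psi_a|_\Sigma=\mathrm{id}$.

The maps $\Psi_a$ are isometries between metrics which converge in $C^\infty$. So their differentials are bounded, and the transformation law of the Christoffel symbols bounds all their higher derivatives. The same is true of their inverses. Any limit is an isometry of the metric of $\sigma_{p_0}$ which fixes $\Sigma$ pointwise, and is therefore the identity. Thus $\Psi_a\to\mathrm{id}$ in $C^\infty$. By the uniqueness in \eqref{slice}, $\mathcal D(p_a,q_a)=0$ for large $a$.

Shrink $\mathcal U$ so that this conclusion holds in $\mathcal U$, and so that $Z\mapsto\Pi\Lie_Z\sigma_p$ is invertible on $\mathcal X$ for $(p,q)\in\mathcal U$. Then $\mathcal D(z(0))=0$. Suppose that
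\[
\mathcal D(z(s))=s^ah+O(s^{a+1}),\qquad1\le a<l.
\]
The conductivity $\sigma_p-\mathcal D(p,q)$ has the same data as $\sigma_q$. By \eqref{derivative},
\[
F_{ij}(z(s))=s^a\int_\Omega h\nabla u_{f_i}\cdot\nabla u_{f_j}+O(s^{a+1}),
\]
where the potentials correspond to $\sigma_{p(0)}$. So $h\in H^m\subset C^1$ lies in the kernel of the derivative of $\Lambda$ at $\sigma_{p(0)}$. By Theorem \ref{linear} and Lemma \ref{killing}, $h=\Lie_Z\sigma_{p(0)}$ with $Z\in\mathcal X$. But $\Pi h=0$ by \eqref{slice}. Hence $Z=0$ and $h=0$, and the lemma follows by induction on $a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{smooth}]
The family $\sigma_p$ extends holomorphically, with values in $L^\infty$, to complex $p$ near $p_0$ and near $q_0$, and it remains coercive there. So all the $F_{ij}$ extend holomorphically to one polydisc around $(p_0,q_0)$.

An increasing sequence of coherent ideal sheaves is locally stationary \cite[Chapter 5, \S6]{GR}. After shrinking $\mathcal U$, there is therefore an $M$ such that, at every point of $\mathcal U$, the germ of each $F_{ij}$ lies in the ideal generated by those with $i,j\le M$. Put
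\[
F=\sum_{i,j\le M}F_{ij}^2.
\]
If $F\equiv0$, then $\mathcal D\equiv0$ by Lemma \ref{curves}, and we are done.

Otherwise we use Hironaka's theorem \cite{Hi}, in the form stated in \cite{At}. After shrinking $\mathcal U$ again, there are a real analytic manifold $\mathcal Y$ and a proper analytic map $\pi$ of $\mathcal Y$ onto $\mathcal U$ with the following property: near each point of $\mathcal Y$, in suitable coordinates $y$ centred there, $F\circ\pi$ is a monomial times a nonvanishing function. Since $F\ge0$, the monomial has the form $y^{2\alpha}$.

Fix an index $a$ with $\alpha_a\ge1$, and a point $y$ with $y_a=0$. Along the curve $z(s)=\pi(y+se_a)$ we have $F=O(s^{2\alpha_a})$. By the choice of $M$, every $F_{ij}$ is $O(s^{\alpha_a})$ along this curve. Lemma \ref{curves} shows that $\mathcal D\circ\pi$ vanishes to order $\alpha_a$ on the hyperplane $\{y_a=0\}$.

This holds for every $a$. Taylor's formula, applied in one variable after another, shows that $\mathcal D\circ\pi$ is $y^\alpha$ times a smooth function. Hence, locally on $\mathcal Y$,
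\[
\|\mathcal D\circ\pi\|_{H^m}\le C|y^\alpha|\le C'\sqrt{F\circ\pi}.
\]
Since $\pi$ is proper and onto, $\|\mathcal D\|_{H^m}\le C\sqrt F$ on a neighbourhood of $(p_0,q_0)$. This is \eqref{main}, with $\Phi=\Phi_0\circ\Psi_{X(p,q)}$.
\end{proof}

\subsection{Layered media}

\begin{proof}[Proof of Theorem \ref{layers}]
The conductivity $\Phi_p^*\sigma_{p,A}$ has the same data as $\sigma_{p,A}$. Its interfaces are fixed, and it is a $C^1$ function of $(p,A)$ with values in $L^\infty$. We show that the derivative of the data with respect to $(p,A)$ is injective.

Suppose that this derivative vanishes in a direction $(e,\dot A)$. Changing the reference layers, we may assume that $\Phi_p=\mathrm{id}$ at the point considered. With $Z=\partial_e\Phi_p$, the derivative of the conductivity is
\[
h=\dot A_i+\Lie_ZA_i\quad\text{in }D_i.
\]
Theorem \ref{linear} gives a gauge field $X$ for $h$ which vanishes on $\Sigma$ near $y_0$. In $D_i$ we have $\Lie_{X-Z}A_i=\dot A_i$. So $X-Z$ is affine in each layer, by Lemma \ref{killing}.

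We claim that $X$ is continuous across each interface $\partial\Omega_i$ and tangent to it. By Definition \ref{gauge}, this is true at every point where $\sigma_\nu\sigma_T$ jumps. On the tangent plane, $\sigma_\nu\sigma_T$ is the adjugate matrix of the restriction of $g$, and it determines this restriction because $n-1\ge2$. Hence, where it does not jump, the difference of the metrics of $A_i$ and $A_{i+1}$ vanishes on the tangent plane. A nonzero quadratic form vanishes on at most two hyperplanes. By condition i) of Definition \ref{layered}, such points therefore form a set with empty interior. The claim follows by continuity.

In $D_1$ the affine field $X-Z$ vanishes on a piece of $\Sigma$ which lies in no hyperplane, so it is zero. By the claim, the affine field $X-Z$ in $D_2$ vanishes on $\partial\Omega_1$, so it is zero as well. Continuing in this way, we find $X=Z$ in every layer. Thus $\dot A=0$, and $Z$ is tangent to all the interfaces. Condition ii) gives $e=0$.

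We conclude by the compactness argument of \cite{Bo,AS}. If the theorem were false, there would be parameters $z_M\ne z_M'$ in the given compact set such that
\[
|\cN_{\sigma_{z_M}}-\cN_{\sigma_{z_M'}}|_M\le|z_M-z_M'|/M.
\]
Pass to a subsequence along which $z_M$, $z_M'$ and $(z_M-z_M')/|z_M-z_M'|$ converge. By (U2) and condition ii), the first two limits coincide. Each measurement is a $C^1$ function of the parameters. So its derivative at the common limit vanishes in the direction of the third limit, which is a unit vector. This contradicts the injectivity just proved.
\end{proof}

\end{document}
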